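\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Communication Complexity of Universal Composition Relations of Arbitrary Depth}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\newcommand{\CC}{\mathrm{D_{cc}}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\Sink}{\mathrm{Sink}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\mSP}{\mathrm{mSP}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\maketitle

\begin{abstract}
In the universal relation $U_n$ two players hold distinct $n$-bit strings and look for a coordinate in which the strings differ. Karchmer, Raz and Wigderson proposed the $d$-fold composition of $U_n$ as a test case for their approach to circuit depth lower bounds. The problem is to show that its communication complexity is about $dn$, and the approach needs $d$ of order $n/\log n$. Edmonds et al.\ and H{\aa}stad and Wigderson proved this for $d=o(\sqrt{n/\log n})$.

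We remove the restriction on the depth. For all $n$ and $d$ the complexity lies between $d(n-1)$ and $d(n+3)$.

We then prove a lifting theorem for arbitrary trees. Composing the search problem of the pebbling formula of a tree with equality on $q$ symbols multiplies its query complexity by $\Theta(\log q)$. This holds for every $q\geq2$, whereas the known lifting theorem for equality needs $q$ to grow with the tree. In the case of a path our proof shows that, over every field, monotone span programs for connectivity in layered graphs of width $q$ and length $\ell$ have size $2^{(\log q\pm O(1))(\log \ell\pm O(1))}$, even when $q$ is a constant.

The lower bounds use the rank method. The matrices are built by a gluing operation whose estimates do not deteriorate when it is repeated.
\end{abstract}

\section{Introduction}

In the Karchmer--Wigderson game of a Boolean function $f$ Alice gets $x\in f^{-1}(1)$, Bob gets $y\in f^{-1}(0)$, and they have to find a coordinate in which $x$ and $y$ differ. The deterministic communication complexity of this game equals the circuit depth of $f$~\cite{KW90}. Karchmer, Raz and Wigderson~\cite{KRW95} conjectured that depth is roughly additive under block composition of functions. They observed that $\mathsf{P}\not\subseteq\mathsf{NC}^1$ would follow by composing a hard function of $n$ bits with itself about $n/\log n$ times.

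As an intermediate problem they suggested proving the same statement for the \emph{universal relation} $U_n$, in which the only promise is $x\neq y$. In its $d$-fold composition $U_n^{\diamond d}$ each player labels the vertices of the complete $n$-ary tree of depth $d$ with bits. The labels of the root differ, and whenever the labels of an inner vertex differ, so do the labels of one of its children. The players have to find a leaf with different labels. They can descend the tree spending about $n$ bits per level, and the question is whether they can do substantially better.

Edmonds, Impagliazzo, Rudich and Sgall~\cite{EIRS01} proved the lower bound $dn-O(d^2\sqrt{n\log n})$. H{\aa}stad and Wigderson~\cite{HW93} used a different method to obtain $(1-o(1))dn$ for $d=o(\sqrt{n/\log n})$. Both bounds break down well before $d$ reaches $n/\log n$. Later work improved the estimates for two levels and replaced one of the two universal relations by a function, see e.g.~\cite{GMWW17,KM18,RMNPR20}.

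The problem can also be phrased as a question about lifting. The relation $U_n^{\diamond d}$ is a promise version of the search problem for the pebbling formula of a tree, composed with equality of single bits. De Rezende et al.~\cite{RMNPRV20}, extending the work of Pitassi and Robere~\cite{PR18}, lifted Nullstellensatz degree to communication complexity with the equality gadget. For a formula with $N$ variables and degree $k$ their theorem needs equality on $\Omega(N/k)$ symbols. They pointed out that a version for one-bit equality would strengthen the results of~\cite{EIRS01,HW93}. Some assumption on the outer problem is necessary here, since equality does not lift the query complexity of arbitrary relations~\cite{LM19}.

The same restriction on the gadget appears for directed connectivity. Grigni and Sipser~\cite{GS95} showed that in layered graphs of width $q$ and length $\ell$ connectivity needs monotone depth $\Omega(\log q\cdot\log\ell)$, and their argument works for constant $q$. For the stronger models of monotone switching networks~\cite{Potechin17} and monotone span programs~\cite{RPRC16,PR18}, the known $N^{\Omega(\log N)}$ bounds on $N$-vertex graphs do not cover bounded width.

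\paragraph*{Our results.}
We determine the complexity of the composition of universal relations up to a constant number of bits per level. The depth is arbitrary and the levels may have different arities. Below $\CC$ denotes deterministic communication complexity, $\LL$ denotes the minimal number of leaves in a protocol, and logarithms are binary.

\begin{theorem}\label{thm:universal}
For all positive integers $d,n_1,\ldots,n_d$ the relation $U=U_{n_1}\diamond\cdots\diamond U_{n_d}$ satisfies
\begin{equation}
\sum_{i=1}^d(n_i-1)\leq\log\LL(U)\leq\CC(U)\leq\sum_{i=1}^d(n_i+3).
\end{equation}
In particular, $\CC(U_n^{\diamond d})\geq d(n-1)$.
\end{theorem}

Next we consider an arbitrary rooted tree $T$. Finding a falsified clause of its pebbling formula amounts to finding a sink in an orientation of $T$. Let $\DT(T)$ be the query complexity of this problem and let $\Sink_{T,q}$ be its composition with equality on $q$ symbols. We show that lifting holds for every size of the gadget.

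\begin{theorem}\label{thm:trees}
For every rooted tree $T$ and every $q\geq2$ we have
\begin{equation}
\frac{\DT(T)-1}{9}\,\log q\leq\CC(\Sink_{T,q})\leq\DT(T)\left(\lceil\log q\rceil+1\right).
\end{equation}
\end{theorem}

When $T$ is a path, the proof extends the bound of Grigni and Sipser to span programs, with the optimal leading constant. Let $\Conn_{q,\ell}$ be directed $s$--$t$ connectivity in graphs with $\ell$ layers of $q$ vertices, and let $\mSP_\F$ denote monotone span program size over $\F$.

\begin{theorem}\label{thm:conn}
For every field $\F$, every $q\geq9$ and every $\ell\geq1$ we have
\begin{equation}
\frac79\left(\frac q3\right)^{\lfloor\log(\ell+2)\rfloor-1}\leq\mSP_\F(\Conn_{q,\ell})\leq(2q)^{\lceil\log(\ell+1)\rceil}.
\end{equation}
The lower bound also holds for the number of edges in monotone switching networks.
\end{theorem}

Thus for fixed $q$ the size is polynomial in $\ell$, with exponent $\log q\pm O(1)$. In contrast, a non-monotone branching program of size $O(\ell)$ can store the set of reachable vertices of the current layer.

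Theorem~\ref{thm:universal} concerns universal relations and does not imply depth lower bounds for non-monotone circuits. We also leave open whether Theorem~\ref{thm:trees} extends from trees to pebbling formulas of all directed acyclic graphs.

All our lower bounds use the rank method of Razborov~\cite{Razborov90}, which G\'al~\cite{Gal01} extended to span programs. The closest earlier argument is the semi-monotone composition theorem of de Rezende, Meir, Nordstr\"om, Pitassi and Robere~\cite{RMNPR20}. It places one universal relation on top of a lifted problem, using tensor products of a matrix $A$ with $A^2=I$ in characteristic two. One level of our construction for Theorem~\ref{thm:universal} is essentially their construction. What we add for this theorem is that the step preserves both its own hypothesis and the promise, so it can be repeated with no accumulating loss.

Theorems~\ref{thm:trees} and~\ref{thm:conn} need more. We glue matrices at an arbitrary vertex, and not only at the root. A long path then has to be reversed at once, and we do this at a cost in rank that does not depend on its length. For large $q$ we replace the identity $A^2=I$ by the condition that $A-I$ has small rank, which gluing preserves over every field. Finally, we show that the best sequence of gluings matches the query complexity of the tree up to a constant factor.

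Section~\ref{sec:prelim} defines the problems and the models. Section~\ref{sec:framework} develops the gluing operation. Theorems~\ref{thm:universal}, \ref{thm:trees} and~\ref{thm:conn} are proved in Sections~\ref{sec:universal}, \ref{sec:trees} and~\ref{sec:paths} respectively. Two auxiliary upper bounds are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Communication Protocols}

A search problem on $X\times Y$ specifies a set of \emph{legal} pairs $(x,y)$ and a non-empty set of valid answers for each of them. Alice knows $x$ and Bob knows $y$. A deterministic protocol is a binary tree in which every inner node belongs to one of the players, who chooses a child as a function of his or her input. The leaves are labeled by answers. The protocol solves the problem if every legal pair reaches a leaf with a valid answer.

The minimal depth of such a protocol is denoted by $\CC$ and the minimal number of leaves by $\LL$, so $\log\LL\leq\CC$. We need only one standard property of protocols. The pairs that reach a given leaf, whether legal or not, form a rectangle $X'\times Y'$, and these rectangles partition $X\times Y$.

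\subsection{Search Problems on Trees}

Let $T$ be a rooted tree with edge set $E$ and let $q\geq2$. The inputs of the players are $x,y\in\Z_q^E$. Labeling an edge is the same as labeling its endpoint farther from the root. A non-root vertex is \emph{marked} if $x_e\neq y_e$ for the edge $e$ joining it to its parent. The root is always marked.

\begin{definition}
Let $T$ be the tree of depth $d$ in which every vertex of depth $i-1$ has $n_i$ children, and let $q=2$. In the relation $U_{n_1}\diamond\cdots\diamond U_{n_d}$ a pair $(x,y)$ is legal if every marked vertex of depth less than $d$ has a marked child. The valid answers are the marked vertices of depth $d$.
\end{definition}

A pair $(x,y)$ also defines an orientation of $T$. An edge $e$ points away from the root if $x_e\neq y_e$, and toward the root otherwise. A \emph{sink} is a vertex with no outgoing edges. Equivalently, it is a marked vertex with no marked children. Every orientation of a tree has a sink.

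\begin{definition}
In the problem $\Sink_{T,q}$ all pairs are legal and the valid answers are the sinks. By $\DT(T)$ we denote the minimal worst-case number of adaptive queries to directions of edges that suffices to find a sink in an unknown orientation of $T$.
\end{definition}

The pebbling formula of $T$ has a variable for each vertex. It states that the root is false and that a vertex is true whenever all its children are. Fix the variable of the root to false and substitute $[x_e=y_e]$ for the other variables. Then the falsified clauses correspond exactly to the sinks.

The following bound is due to Tardos and Zwick~\cite{TZ97}. We recall the protocol in Appendix~\ref{app:protocol}.

\begin{lemma}[\cite{TZ97}]\label{lem:tz}
For every $n$ we have $\CC(U_n)\leq n+3$.
\end{lemma}

\subsection{Monotone Span Programs}

A monotone span program over a field $\F$ consists of a non-zero target vector $\tau$ and vectors $r_1,\ldots,r_M$, each labeled by an input variable. It accepts an input if $\tau$ lies in the span of the vectors whose labels are set to $1$. Its size is $M$.

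Over every field, a monotone formula with $M$ leaves and a monotone (undirected) switching network with $M$ edges can be simulated by a monotone span program of size at most $M$~\cite{KW93}.

\section{Rank framework}\label{sec:framework}

\subsection{Lower bounds from matrices}

A \emph{matrix on $E$} is a matrix over $\F$ whose rows and columns are indexed by $\Z_q^E$. For $E=\varnothing$ it has a single entry. Its \emph{support} is the set of pairs $(x,y)$ with a non-zero entry, and its \emph{relative rank} is
\begin{equation}
\rho(A)=\frac{\rk A}{q^{|E|}}.
\end{equation}
The tensor product of matrices on disjoint sets is a matrix on their union. We have
\begin{equation}
\rho(A)\leq1,\qquad\rho(A+B)\leq\rho(A)+\rho(B),\qquad\rho(A\otimes B)=\rho(A)\rho(B).
\end{equation}
All identity matrices are denoted by $I$.

\begin{definition}
Let $A$ be a matrix on the edge set of a rooted tree $T$. For a vertex $w$ let $A^w(x,y)=A(x,y)$ if $w$ is a sink for $(x,y)$, and let $A^w(x,y)=0$ otherwise. We set
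\begin{equation}
\err(A)=\max_w\rho(A^w).
\end{equation}
\end{definition}

The next lemma is the rank bound of~\cite{Razborov90}, stated in a form that allows a promise.

\begin{lemma}\label{lem:rank}
Suppose a protocol with $M$ leaves outputs a sink on every pair in the support of $A$. Then $\rho(A)\leq M\cdot\err(A)$.
\end{lemma}

\begin{proof}
Consider a leaf with rectangle $R$ and answer $w$. The vertex $w$ is a sink for every pair in $R$ on which $A$ is non-zero. Hence the submatrices of $A$ and $A^w$ on $R$ coincide, and their rank is at most $\rk A^w$. The $M$ rectangles partition the entries of $A$, so the lemma follows from subadditivity of rank.
\end{proof}

\subsection{Gluing matrices at a vertex}

We first need a matrix that enforces a given orientation and is close to the identity.

\begin{definition}
For a non-empty $P\subseteq E$ let $\mathbf{1}_P\in\Z_q^E$ be its characteristic vector. Define a matrix on $E$ by
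\begin{equation}
S_P(x,y)=\begin{cases}
-1&\text{if }y-x=c\cdot\mathbf{1}_P\text{ for some }c\in\Z_q\setminus\{0\},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
We also set $S_\varnothing=I$.
\end{definition}

\begin{lemma}\label{lem:shift}
Every pair in the support of $S_P$ differs exactly in the coordinates of $P$. Moreover, $\rho(S_P-I)\leq1/q$.
\end{lemma}

\begin{proof}
The first claim holds by definition. For non-empty $P$ the entry $(I-S_P)(x,y)$ equals $1$ if $x$ and $y$ lie in the same coset of the subgroup generated by $\mathbf{1}_P$, and equals $0$ otherwise. This subgroup has order $q$. Thus $I-S_P$ is block diagonal, with all-ones blocks of size $q\times q$.
\end{proof}

It is important that all coordinates of $P$ are shifted by the same $c$. Independent shifts would give $1-(1-1/q)^{|P|}$ instead of $1/q$, which is useless for $|P|\gg q$.

Now fix a vertex $v$ of $T$, and let $T_1,\ldots,T_m$ be the components of $T-v$. We root each $T_i$ at its vertex closest to the root of $T$, so that a pair $(x,y)$ orients the edges of $T_i$ in the same way in $T_i$ and in $T$. Let $e_i$ be the edge joining $v$ to $T_i$, and let $E_i$ consist of $e_i$ and the edges of $T_i$. The sets $E_1,\ldots,E_m$ partition $E$.

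Let $P_i$ be the set of edges of $E_i$ that lie on the path from the root of $T$ to $v$. If $e_i$ joins $v$ to its parent, then $P_i$ is this whole path. Otherwise $P_i$ is empty. Define a matrix on $E_i$ by
\begin{equation}
\In_i=S_{P_i}.
\end{equation}
On the support of $\In_i$ all edges of $E_i$ point toward $v$.

Suppose that for some $1\leq k\leq m$ we are given matrices $A_1,\ldots,A_k$ on the edge sets of $T_1,\ldots,T_k$. Let $O_i$ be the matrix on $\{e_i\}$ equal to $I$ if $e_i$ joins $v$ to its parent, and equal to $S_{\{e_i\}}$ otherwise. For $i\leq k$ define matrices on $E_i$ by
\begin{equation}
\Out_i=O_i\otimes A_i,\qquad\Delta_i=\In_i-\Out_i.
\end{equation}
On the support of $\Out_i$ the edge $e_i$ points away from $v$.

\begin{definition}
The result of \emph{gluing} $A_1,\ldots,A_k$ at $v$ is the following matrix on $E$:
\begin{equation}\label{eq:glue}
A=\left(\bigotimes_{i\leq k}\In_i-\bigotimes_{i\leq k}\Delta_i\right)\otimes\bigotimes_{i>k}\In_i.
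\end{equation}
\end{definition}

\begin{lemma}\label{lem:glue}
If $\rho(\Delta_i)\leq\gamma$ for all $i\leq k$, then the glued matrix satisfies
\begin{equation}
\err(A)\leq\gamma^{k-1}\max_{i\leq k}\err(A_i).
\end{equation}
\end{lemma}

\begin{proof}
The vertex $v$ is a sink if and only if every $e_i$ points toward $v$. Passing from $A$ to $A^v$ therefore acts linearly on each tensor factor, by erasing the entries for which $e_i$ points away from $v$. This keeps $\In_i$ and erases $\Out_i$, so it turns $\Delta_i$ into $\In_i$. The two products in~\eqref{eq:glue} cancel and $A^v=0$.

Now let $w$ be a vertex of $T_i$. Whether $w$ is a sink depends only on the coordinates in $E_i$, so passing to $A^w$ acts only on the $i$th factor. It erases $\In_i$, because on the support of $\In_i$ the vertex $w$ has an outgoing edge toward $v$. In particular, $A^w=0$ if $i>k$.

Let $i\leq k$. On the support of $\Out_i$ the edge $e_i$ points into $T_i$, so $w$ is a sink of $T$ exactly when it is a sink of $T_i$. Hence $\Out_i$ turns into $O_i\otimes A_i^w$, and
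\begin{equation}
A^w=(O_i\otimes A_i^w)\otimes\bigotimes_{j\leq k,\ j\neq i}\Delta_j\otimes\bigotimes_{j>k}\In_j.
\end{equation}
The relative rank of this matrix is at most $\rho(A_i^w)\gamma^{k-1}$.
\end{proof}

\subsection{Properties preserved by gluing}

To apply Lemma~\ref{lem:glue} repeatedly we need a property of the matrices $A_i$ that bounds $\rho(\Delta_i)$ and is inherited by $A$. We use different properties for small and large gadgets.

\begin{definition}
We consider two settings.
\begin{itemize}
\item In the \emph{binary setting} $q=2$, $\F=\F_2$ and $\gamma=1/2$. A matrix $A$ is \emph{good} if $A(x,y)$ depends only on $x\oplus y$ and the entries of each row sum to $1$.
\item In the \emph{large setting} $q\geq9$, the field is arbitrary and $\gamma=3/q$. A matrix $A$ is \emph{good} if $\rho(A-I)\leq2/q$.
\end{itemize}
\end{definition}

The identity matrix is good in both settings.

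\begin{lemma}\label{lem:binary}
In the binary setting every good matrix has relative rank $1$. If $k\geq1$ and $A_1,\ldots,A_k$ are good, then $\rho(\Delta_i)\leq1/2$ for all $i\leq k$ and the glued matrix is good.
\end{lemma}

\begin{proof}
Let $\Pi_z$ be the permutation matrix of the map $x\mapsto x\oplus z$. A matrix whose entries depend only on $x\oplus y$ has the form $B=\sum_z b_z\Pi_z$, and each of its rows sums to $\sigma(B)=\sum_zb_z$. The matrices $\Pi_z$ commute and square to $I$. Since we work over $\F_2$, the mixed terms in $B^2$ cancel and
\begin{equation}
B^2=\sigma(B)\cdot I.
\end{equation}
If $\sigma(B)=1$, then $B$ is invertible. If $\sigma(B)=0$, then the image of $B$ lies in its kernel, so $\rho(B)\leq1/2$.

Matrices of this form are closed under sums and tensor products. The function $\sigma$ is additive on sums and multiplicative on tensor products. In the binary setting $S_P=\Pi_{\mathbf{1}_P}$, so $\sigma(\In_i)=\sigma(\Out_i)=1$ and $\sigma(\Delta_i)=0$. This gives $\rho(\Delta_i)\leq1/2$. By~\eqref{eq:glue} it also gives $\sigma(A)=1$.
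\end{proof}

\begin{lemma}\label{lem:large}
In the large setting every good matrix has relative rank at least $7/9$. If $k\geq2$ and $A_1,\ldots,A_k$ are good, then $\rho(\Delta_i)\leq3/q$ for all $i\leq k$ and the glued matrix is good.
\end{lemma}

\begin{proof}
A good matrix has relative rank at least $1-2/q\geq7/9$.

For the bound on $\Delta_i$ write
\begin{equation}
\Delta_i=(\In_i-I)-(O_i-I)\otimes A_i-I\otimes(A_i-I).
\end{equation}
If $e_i$ joins $v$ to its parent, the second term vanishes. Otherwise the first term vanishes. By Lemma~\ref{lem:shift} the remaining one of these two terms has relative rank at most $1/q$. The third term has relative rank at most $2/q$, and thus $\rho(\Delta_i)\leq3/q$.

At most one of the matrices $\In_1,\ldots,\In_m$ differs from $I$. Therefore~\eqref{eq:glue} gives
\begin{equation}
\rho(A-I)\leq\rho\Big(\bigotimes_{i\leq m}\In_i-I\Big)+\prod_{i\leq k}\rho(\Delta_i)\leq\frac1q+\frac9{q^2}\leq\frac2q.
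\end{equation}
\end{proof}

\section{Composition of Universal Relations}\label{sec:universal}

In this section we glue only at the root. The point to check is that the resulting matrix vanishes outside the promise.

\begin{lemma}\label{lem:promise}
In the binary setting there is a good matrix $A$ such that every pair in its support is legal for $U_{n_1}\diamond\cdots\diamond U_{n_d}$ and
\begin{equation}
\err(A)\leq2^{-\sum_{i=1}^d(n_i-1)}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$ the tree is a single vertex, the only pair is legal, and we take $A=I$.

For $d\geq1$ let $A'$ be the matrix for the arities $n_2,\ldots,n_d$. Glue $n_1$ copies of $A'$ at the root, one for each child. By Lemmas~\ref{lem:binary} and~\ref{lem:glue} the result $A$ is good and $\err(A)\leq2^{-(n_1-1)}\err(A')$.

Since we glue at the root, $\In_i=I$ for all $i$. Expanding~\eqref{eq:glue} over $\F_2$ we get
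\begin{equation}
A=\sum_{\varnothing\neq K\subseteq\{1,\ldots,n_1\}}\ \bigotimes_{i\in K}\left(S_{\{e_i\}}\otimes A'\right)\otimes\bigotimes_{i\notin K}I.
\end{equation}
If $A(x,y)\neq0$, then the term of some non-empty $K$ is non-zero at $(x,y)$. For $i\notin K$ the subtree $T_i$ contains no marked vertices. For $i\in K$ the $i$th child of the root is marked, and the restriction of $(x,y)$ to $T_i$ lies in the support of $A'$. By the induction hypothesis every marked inner vertex of $T_i$ has a marked child. The root has a marked child because $K$ is non-empty. Hence $(x,y)$ is legal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take the matrix $A$ from Lemma~\ref{lem:promise}. By Lemma~\ref{lem:binary} we have $\rho(A)=1$. On every pair in the support of $A$ a protocol for $U$ outputs a marked vertex of depth $d$, and such a vertex is a sink. Lemma~\ref{lem:rank} now gives
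\begin{equation}
\LL(U)\geq2^{\sum_{i=1}^d(n_i-1)}.
\end{equation}

For the upper bound the players start at the root. At a marked vertex of depth $i-1$ their labels on the $n_i$ edges to its children form distinct strings. By Lemma~\ref{lem:tz} they find a marked child with $n_i+3$ bits and move to it.
\end{proof}

\section{Relation between \texorpdfstring{$\CC(\Sink_{T,q})$}{communication complexity} and \texorpdfstring{$\DT(T)$}{query complexity}}\label{sec:trees}

For a general tree the root may be a poor place to glue. On a path, for example, gluing at an endpoint gains nothing. The following parameter measures the gain from the best sequence of gluings. It does not depend on the choice of the root.

\begin{definition}
The \emph{splitting number} $s(T)$ is $0$ if $T$ has at most one edge. Otherwise
\begin{equation}
s(T)=\max\left(k-1+\min_{i\leq k}s(T_i)\right),
\end{equation}
where the maximum is over all vertices $v$ and all choices of $k\geq2$ distinct components $T_1,\ldots,T_k$ of $T-v$.
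\end{definition}

A tree with at least two edges has a vertex of degree at least $2$, so its splitting number is defined and positive.

\begin{lemma}\label{lem:monotone}
If $S$ is a subtree of $T$, then $s(S)\leq s(T)$.
\end{lemma}

\begin{proof}
We use induction on the size of $T$ and may assume that $s(S)>0$. For every vertex $v$ of $S$, distinct components of $S-v$ lie in distinct components of $T-v$. It remains to apply the induction hypothesis to the components that attain the maximum for $S$.
\end{proof}

\begin{lemma}\label{lem:certificate}
In each of the two settings, for every rooted tree $T$ there is a good matrix $A$ on its edge set with $\err(A)\leq\gamma^{s(T)}$.
\end{lemma}

\begin{proof}
If $s(T)=0$, take $A=I$. Otherwise let $v$ and $T_1,\ldots,T_k$ attain the maximum in the definition of $s(T)$. By induction there are good matrices $A_i$ with $\err(A_i)\leq\gamma^{s(T_i)}$. Glue them at $v$. By Lemma~\ref{lem:binary} or Lemma~\ref{lem:large} the result is good and $\rho(\Delta_i)\leq\gamma$. By Lemma~\ref{lem:glue},
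\begin{equation}
\err(A)\leq\gamma^{k-1+\min_{i\leq k}s(T_i)}=\gamma^{s(T)}.
\end{equation}
\end{proof}

The splitting number is never much smaller than the query complexity.

\begin{lemma}\label{lem:queries}
For every tree $T$ we have $\DT(T)\leq3s(T)+1$.
\end{lemma}

We prove this lemma in Appendix~\ref{app:queries}.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
For the upper bound the players simulate an optimal query algorithm. To learn the direction of an edge $e$, Alice sends $x_e$ and Bob replies whether $x_e=y_e$.

For the lower bound let $s=s(T)$. By Lemma~\ref{lem:queries} it suffices to show that
\begin{equation}\label{eq:goal}
\CC(\Sink_{T,q})\geq\frac s3\log q,
\end{equation}
and we may assume that $s\geq1$.

Suppose that $q\leq8$. Restricting the inputs to $\{0,1\}^E$ turns a protocol for $\Sink_{T,q}$ into a protocol for $\Sink_{T,2}$. By Lemmas~\ref{lem:rank}, \ref{lem:binary} and~\ref{lem:certificate} it has at least $2^s$ leaves. Since $\log q\leq3$, this gives~\eqref{eq:goal}.

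Suppose that $q\geq9$. By Lemmas~\ref{lem:rank}, \ref{lem:large} and~\ref{lem:certificate} every protocol has at least $\frac79(q/3)^s$ leaves. We have $q/3\geq q^{1/2}$ and $9/7<9^{1/6}\leq q^{s/6}$. Thus the number of leaves is at least $q^{s/3}$, which gives~\eqref{eq:goal}.
\end{proof}

\section{The Case of Paths}\label{sec:paths}

Consider the directed graph with layers $0,1,\ldots,\ell+1$. Layer $0$ consists of a vertex $s$, layer $\ell+1$ consists of a vertex $t$, and layer $i$ is $\{i\}\times\Z_q$ for $1\leq i\leq\ell$. The function $\Conn_{q,\ell}$ has one variable for each possible edge from a layer to the next one. It equals $1$ if the present edges contain a path from $s$ to $t$.

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
For the upper bound, express reachability between two vertices as an OR, over the $q$ vertices of the middle layer, of an AND of two reachability statements. After $\lceil\log(\ell+1)\rceil$ levels of recursion only single edges remain. The resulting monotone formula has at most $(2q)^{\lceil\log(\ell+1)\rceil}$ leaves.

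For the lower bound let $T$ be the path $w_0,\ldots,w_\ell$ rooted at $w_\ell$. We write $x_i,y_i$ for the labels of the edge $w_{i-1}w_i$. A path on $2^{r+1}-1$ vertices has splitting number at least $r$, as one sees by repeatedly removing the middle vertex. By Lemma~\ref{lem:monotone} we have $s(T)\geq r$ for $r=\lfloor\log(\ell+2)\rfloor-1$. Lemmas~\ref{lem:large} and~\ref{lem:certificate} give a matrix $A$ over $\F$ with
\begin{equation}
\rho(A)\geq\frac79,\qquad\err(A)\leq\left(\frac3q\right)^r.
\end{equation}

For $x\in\Z_q^\ell$ let $G_x$ be the path $s,(1,x_1),\ldots,(\ell,x_\ell),t$. For $y\in\Z_q^\ell$ let $H_y$ contain all possible edges except those leaving the set $\{s,(1,y_1),\ldots,(\ell,y_\ell)\}$. The function accepts $G_x$ and rejects $H_y$.

Suppose an edge from layer $i$ to layer $i+1$ belongs to $G_x$ but not to $H_y$. Then either $i=0$ or $x_i=y_i$, and either $i=\ell$ or $x_{i+1}\neq y_{i+1}$. In other words, $w_i$ is a sink for $(x,y)$.

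The rest of the argument follows~\cite{Gal01}. Consider a monotone span program for $\Conn_{q,\ell}$ with target $\tau$ and vectors $r_1,\ldots,r_M$. Since it accepts $G_x$, we can write $\tau=\sum_j\alpha_j(x)r_j$, where $\alpha_j(x)=0$ unless the label of $r_j$ belongs to $G_x$. Since it rejects $H_y$, there is a linear functional $\lambda_y$ with $\lambda_y(\tau)=1$ that vanishes on all vectors whose labels belong to $H_y$. Setting $\beta_j(y)=\lambda_y(r_j)$ we get
\begin{equation}
\sum_{j=1}^M\alpha_j(x)\beta_j(y)=1\qquad\text{for all }x,y.
\end{equation}

Let the label of $r_j$ start in layer $i(j)$. If $\alpha_j(x)\beta_j(y)\neq0$, then this label belongs to $G_x$ but not to $H_y$, so $w_{i(j)}$ is a sink. Therefore
\begin{equation}
A(x,y)=\sum_{j=1}^M\alpha_j(x)\,A^{w_{i(j)}}(x,y)\,\beta_j(y).
\end{equation}
Scaling rows and columns does not increase rank. Hence $\rho(A)\leq M\cdot\err(A)$ and $M\geq\frac79(q/3)^r$. The bound for switching networks follows from their simulation by span programs.
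\end{proof}

\appendix

\section{A Protocol for the Universal Relation}\label{app:protocol}

\begin{proof}[Proof of Lemma~\ref{lem:tz}]
The players alternate for $n+1$ turns, sending one bit per turn. Initially both are \emph{unlocked}. At turn $j$ the speaker acts as follows.
\begin{itemize}
\item A speaker who is already locked sends $0$.
\item If the speaker is unlocked, $j\geq2$, and the bit received at turn $j-1$ differs from the speaker's own bit number $j-1$, then the speaker becomes locked and sends $1$.
\item Otherwise the speaker sends his or her own bit number $j$, or $0$ if $j=n+1$.
\end{itemize}
Finally, each player announces with one bit whether he or she is locked.

Let $i$ be the first coordinate in which the inputs differ. Nobody becomes locked during the first $i$ turns, and the speaker of turn $i+1$ becomes locked. For each locked player the transcript shows the turn of locking, since it is the last of the $n+1$ turns at which this player sent $1$. The earliest turn of locking is $i+1$, so the transcript determines $i$.
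\end{proof}

\section{Splitting Number and Query Complexity}\label{app:queries}

\begin{proof}[Proof of Lemma~\ref{lem:queries}]
We use the following observation. If an edge $e$ points into a component $S$ of $T-e$, then every sink of $S$ is a sink of $T$. After querying $e$ we may therefore continue the search in $S$.

The proof is by induction on $s=s(T)$. If $s=0$, the tree has at most one edge and one query suffices.

Let $s\geq1$, and call a subtree \emph{heavy} if its splitting number equals $s$. By Lemma~\ref{lem:monotone} all other subtrees have splitting number at most $s-1$. For every vertex $v$ at most one component of $T-v$ is heavy, since two heavy components would give $s(T)\geq s+1$.

We claim that with at most one query we can reduce the search to a subtree $S$ with a vertex $v$ such that all components of $S-v$ are non-heavy components of $T-v$. If for some vertex $v$ no component of $T-v$ is heavy, take $S=T$.

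Otherwise let every vertex select the edge leading to its heavy component. There are more vertices than edges, so some edge $uv$ is selected by both endpoints. Query this edge, and assume by symmetry that it points to $v$. Let $S$ be the component of $T-uv$ containing $v$. The only heavy component of $T-v$ contains $u$ and is disjoint from $S$, which proves the claim.

Let $T_1,\ldots,T_m$ be the components of $S-v$, in non-increasing order of splitting numbers. We have $s(T_1)\leq s-1$. For $i\geq2$ the definition of $s(T)$, applied to $T_1,\ldots,T_i$, gives
\begin{equation}
s(T_i)\leq s-i+1.
\end{equation}
In particular, $m\leq s+1$.

Query the edges joining $v$ to $T_1,T_2,\ldots$ in this order, until one of them points away from $v$. If none does, then $v$ is a sink, and we have made at most $1+m\leq s+2\leq3s+1$ queries. If the $i$th edge is the first that does, find a sink in $T_i$ using the induction hypothesis. For $i=1$ the total number of queries is at most
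\begin{equation}
2+3(s-1)+1=3s.
\end{equation}
For $i\geq2$ it is at most
\begin{equation}
1+i+3(s-i+1)+1=3s+5-2i\leq3s+1.
\end{equation}
\end{proof}

\end{document}
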